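\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Hi}{\mathcal H}
\newcommand{\En}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}

\title[Semi-classical properties of Laughlin states]{Semi-classical properties of Laughlin states: projective flatness and topological order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geometric quantization, Laughlin state, adiabatic connection, theta function, Coulomb gas}
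\subjclass{53D50, 81V70, 14K25, 82B21}

\begin{document}

\begin{abstract}
The Laughlin states of $N$ particles at filling $1/m$ on a closed surface form a vector bundle over the space of complex structures, magnetic potentials and positions of quasi-holes. We prove, for every $m$ and every genus, that its $L^2$ connection is projectively flat modulo $O(N^{-\infty})$, and modulo $O(e^{-cN})$ for real analytic data. To the same accuracy, parallel transport is that of theta functions of level $m$ and the Hall conductance is $1/m$. We also prove that no observable localized in a disc distinguishes these states, and we obtain the Hall viscosity and the fractional charge. Neither screening nor a spectral gap is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Geometric quantization produces one Hilbert space for each compatible complex structure of a prequantized symplectic manifold. These spaces form a bundle, on which orthogonal projection defines a connection. If the connection were projectively flat, parallel transport would remove the dependence on the complex structure. Ginzburg and Montgomery \cite{GM} showed that this fails for many manifolds, and Foth and Uribe \cite{FU} found that the curvature does not even decay in the semi-classical limit. Charles \cite{Ch} proved that half-forms cancel its leading term. The resulting identifications are natural, and functorial up to an error of the order of the Planck constant. They yield asymptotic representations of the automorphism group of the prequantum bundle, see also \cite{CP}.

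On a surface, the quantum space is the lowest Landau level of one particle, and the connection describes adiabatic transport. For the interacting particles of the fractional quantum Hall effect, a much stronger independence has been expected since the work of Wen and Niu \cite{WN}. When the number of particles is large, the connection should be projectively flat up to an exponentially small error, with the holonomy of abelian Chern--Simons theory. We prove this for all Laughlin states.

\subsection{Laughlin states}

Let $(M,\om)$ be a closed connected symplectic surface of genus $g\ge1$ and area $1$. Let $L$ be a Hermitian line bundle with a connection of curvature $-2\pi i\om$. Fix integers $m\ge1$ and $q\ge0$, and for $N\ge 2g$ put
\[
k=m(N+g-1)+q .
\]
Let $\mathcal P_N$ be the space of $L^2$ sections of $(L^k)^{\boxtimes N}\to M^N$ which are symmetric if $m$ is even and antisymmetric if $m$ is odd.

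A \emph{parameter} is a triple $b=(j,\al,\eta)$. Here $j$ is a positive complex structure, $\al$ is a real one-form, and $\eta=(\eta_1,\dots,\eta_q)$ consists of distinct points, the quasi-holes. The connection $\nabla^{L^k}-2\pi i\al$ makes $L^k$ holomorphic over $(M,j)$. The space of Laughlin states \cite{La} is the subspace $\Q_N(b)\subset\mathcal P_N$ of holomorphic sections which vanish to order at least $m$ on the diagonals $z_p=z_r$ and vanish on the hypersurfaces $z_p=\eta_l$. It has dimension $m^g$. We write $\Pi_N$ for its orthogonal projector and study the connection
\[
\nabla^{\Q_N}=\Pi_N\circ d
\]
over the space of parameters. Its curvature is denoted by $R^{\Q_N}$.

The states were written in terms of theta functions by Haldane and Rezayi \cite{HR} on the torus, and by Iengo and Li \cite{IL} and Klevtsov \cite{Kl} in higher genus. Their scalar products are integrals over a Coulomb gas. For $m=1$ the gas is free, and the curvature is known \cite{ASZ,KMMW}. On a flat torus without quasi-holes, translation symmetry gives projective flatness. In general, Klevtsov and Zvonkine \cite{KZ} computed the rank and the Chern classes over the space of magnetic fluxes. They found those of a projectively flat bundle, and proposed projective flatness as the test for a topological state of matter.

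Chern classes do not control the connection itself. The predictions for it, due to Read \cite{Re} and developed for instance in \cite{KW}, rest on the hypothesis that the Coulomb gas screens. To our knowledge this hypothesis is unproved for every $m\ge2$, and it is expected to fail for large $m$. The theorems on the Hall conductance of lattice systems in \cite{HM,BBDF} assume a spectral gap.

\subsection{Main results}

The symbol $O(\eps_N)$ stands for two statements. The quantity is $O(N^{-\infty})$, uniformly on compact subsets of any smooth finite-dimensional family of parameters. If $\om$ and the family are real analytic, it is uniformly $O(e^{-cN})$ for some $c>0$. The second case includes hyperbolic surfaces in a constant magnetic field.

Let $\T=H^1(M,\R)/H^1(M,\Z)$, with the symplectic form $\Omega(\al,\beta)=\int\al\wedge\beta$. Fix a Hermitian line bundle $\Theta\to\T$ with a connection of curvature $-2\pi im\Omega$. Each $j$ makes $\T$ an abelian variety. The holomorphic sections of $\Theta$ form the space $\Hi(j)$ of theta functions of level $m$.

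The automorphisms of $\Theta$ which preserve its metric and connection and cover translations form the \emph{Heisenberg group}. It is a central extension of $H^1(M,\Z/m)$, and its representations $\Hi(j)$ are irreducible and mutually equivalent. Let $U(j_0,j_1):\Hi(j_0)\to\Hi(j_1)$ be a unitary intertwiner. It is unique up to a phase.

In section \ref{sec:prel} we recall an explicit isomorphism
\[
I_N(b):\Hi(j)\to\Q_N(b).
\]
It is defined up to the action of the Heisenberg group. Along a path we always choose it continuously.

\begin{theo}\label{th:unit}
One has $I_N(b)^*I_N(b)=\Id+O(\eps_N)$.
\end{theo}

\begin{theo}\label{th:flat}
The connection $\nabla^{\Q_N}$ has the following properties.
\begin{enumerate}
\item The traceless part of its curvature is $O(\eps_N)$.
\item Parallel transport along a path from $b_0$ to $b_1$ is, up to a phase,
\[
I_N(b_1)\,U(j_0,j_1)\,I_N(b_0)^{-1}+O(\eps_N).
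\]
\item If only $\al$ varies, in harmonic directions $\beta$ and $\beta'$, then
\[
R^{\Q_N}(\beta,\beta')=\frac{2\pi i}{m}\Bigl(\int_M\beta\wedge\beta'\Bigr)\Id+O(\eps_N).
\]
\end{enumerate}
\end{theo}

The last formula says that the Hall conductance is $1/m$ in every state, with no average over the fluxes. The second one gives the holonomy.

\begin{cor}\label{cor:hol}
\begin{enumerate}
\item Let $q=0$ and $\al=0$. Up to a phase and modulo $O(N^{-\infty})$, parallel transport between two complex structures is independent of the path. Let $\Phi$ be an automorphism of the prequantum bundle $L$ covering $\phi$. Then $\Phi^*$ followed by parallel transport from $\phi^*j$ to $j$ is conjugate by $I_N$, modulo $O(N^{-\infty})$, to a unitary map which normalizes the Heisenberg group and induces $\phi^*$ on $H^1(M,\Z/m)$.
\item Let $T_\gamma$ be the holonomy obtained by moving one quasi-hole around a loop $\gamma$. Then
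\[
T_\gamma T_{\gamma'}=e^{\pm2\pi i(\gamma\cdot\gamma')/m}\,T_{\gamma'}T_\gamma+O(\eps_N),
\]
where the sign depends only on the convention for intersection numbers.
\end{enumerate}
\end{cor}

So the projective spaces of Laughlin states have natural identifications which are functorial to all orders, and symplectomorphisms act on them through the finite metaplectic representation.

Say that a bounded operator on $\mathcal P_N$ is \emph{localized} in $D\subset M$ if it commutes with $u^{\otimes N}$ for every unitary operator $u$ of $L^2(M,L^k)$ which is the identity on $L^2(D,L^k)$. This includes all bounded observables of the particles lying in $D$, however many particles they involve. The next statement is the property usually called topological order.

\begin{theo}\label{th:top}
Let $\al$ be closed and let $D\subset M$ be a closed disc. For every operator $O_N$ localized in $D$ there is $\lambda\in\C$ such that, for all $n$,
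\[
\|\Pi_NO_N\Pi_N-\lambda\Pi_N\|\le C_nN^{-n}\|O_N\| .
\]
The constants $C_n$ are independent of $N$ and $O_N$.
\end{theo}

Our last result gives the Hall viscosity and the charge of a quasi-hole. For $f\in C^\infty(M,\R)$ define $X$ by $\iota_X\om=df$. Let $\Op_N(f)$ be the sum over the $N$ variables of the prequantum operator $f-(2\pi ik)^{-1}\nabla_X$.

\begin{theo}\label{th:visc}
\begin{enumerate}
\item Let $q=0$ and $\al=0$. Let $j_\tau$ have a Beltrami coefficient $\mu_\tau$ depending holomorphically on $\tau$ in a disc. Then, as currents,
\[
\frac{\operatorname{tr}R^{\Q_N}}{N\,m^g}\longrightarrow-\frac m2\Bigl(\int_M\frac{|\partial_\tau\mu_\tau|^2}{(1-|\mu_\tau|^2)^2}\,\om\Bigr)d\tau\wedge d\bar\tau .
\]
\item Let $f$ be locally constant near the quasi-holes. Uniformly in the unit vector $\Psi\in\Q_N(b)$,
\[
\Op_N(f)\Psi=\Bigl(N\int_Mf\om+\lambda_0(f)-\frac1m\sum_lf(\eta_l)\Bigr)\Psi+o(1),
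\]
where $\lambda_0(f)$ is independent of $N$ and $\eta$.
\end{enumerate}
\end{theo}

The first limit is the value predicted in \cite{Re}. Per particle, it is $m$ times the mean of the term which half-forms cancel in \cite{Ch}. We do not determine the term of order one in the scalar curvature, nor the scalar phase produced by exchanging two quasi-holes.

The proofs use the motion of all particles under a symplectic flow. A flow with non-zero flux moves their Abel--Jacobi sum at speed $N$, while its cost in energy is only of order $N$. This makes the sum equidistributed in $\T$, and gives theorems \ref{th:unit} and \ref{th:flat}. For the other two theorems we also show that the gas carries no macroscopic shear stress.

Several ideas come from earlier work. Slowly varying displacements are the classical tool against crystalline order in dimension two \cite{FP}, and Lebl\'e \cite{Le} used area-preserving ones for the Coulomb gas. Imaginary displacements go back to McBryan and Spencer \cite{MS}. Lemma \ref{lem:energy} is a version of the commutator estimates of \cite{LS,RS}. Proposition \ref{prop:stress} is the analogue on surfaces of the anisotropy bounds obtained in the plane in \cite{LS,BBNY}. We prove it differently, with Morrey's rank-one oscillations \cite{Mo}, in the spirit of Fonseca's work on elastic crystals \cite{Fo}.

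Section \ref{sec:prel} expresses the states through theta functions, and section \ref{sec:gas} contains the energy estimates. Theorem \ref{th:unit} is proved in section \ref{sec:unit}, and theorem \ref{th:flat} with its corollary in section \ref{sec:geo}. Section \ref{sec:stress} treats the stress. Theorems \ref{th:top} and \ref{th:visc} are proved in sections \ref{sec:top} and \ref{sec:visc}.

\section{Preliminaries}\label{sec:prel}

\subsection{Factorization of the states}

Give $M$ the metric $\om(\cdot,j\cdot)$, with distance $d$ and Laplacian $\Delta\ge0$. Let $G$ be the kernel of $2\pi\Delta^{-1}$, normalized by $\int G(x,\cdot)\om=0$. In a holomorphic coordinate, $G(x,y)+\log|x-y|$ is smooth. Define $\rho$ by $G(x,y)=-\log d(x,y)+\rho(x)+o(1)$ as $y\to x$.

Identify $\T$ with $\operatorname{Pic}^0(M,j)$ through the flat connections $d-2\pi i\beta$. For any real one-form $\al$, let $[\al]\in\T$ be the class of its harmonic part. We use the Abel--Jacobi map
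\[
A:M\to\T,\qquad A(y)=[\mathcal O(y)\otimes L^{-1}].
\]
We need three classical facts \cite{BL}.
\begin{itemize}
\item The bundle $A^*\Theta$ has degree $mg$, and $(A+w)^*\Theta\simeq A^*\Theta\otimes w^{-m}$ for $w\in\T$.
\item A line bundle on $M^N$ is trivial if it is trivial on every curve obtained by fixing $N-1$ variables.
\item For $N\ge2g-1$, the $N$-th symmetric power of $M$ is a bundle of projective spaces over $\T$.
\end{itemize}

Choose one of the $m^{2g}$ solutions $c\in\T$ of
\begin{equation}\label{eq:c}
mc=[A^*\Theta\otimes L^{-mg}]-[\al]+\sum_lA(\eta_l).
\end{equation}
It does not depend on $N$. For $z\in M^N$ set
\[
S(z)=c+\sum_pA(z_p),\qquad H(z)=\sum_{p\ne r}G(z_p,z_r).
\]
Put also $V=2\sum_lG(\cdot,\eta_l)+v$, where $v$ is the function of mean zero with $\frac i{2\pi}\partial\bar\partial v=mg\,\om+d\al-mA^*\Omega$. The following description is essentially that of \cite{Kl,KZ}.

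\begin{prop}\label{prop:fact}
The bundle $(L^k)^{\boxtimes N}\otimes S^*\Theta^{-1}$ has a holomorphic section $J$ with divisor $m\sum_{p<r}\{z_p=z_r\}+\sum_{p,l}\{z_p=\eta_l\}$. It is unique up to a constant, and
\begin{equation}\label{eq:norm}
\log|J(z)|^2=-mH(z)-\sum_pV(z_p)+\text{\rm constant}.
\end{equation}
The map $\theta\mapsto J\,S^*\theta$ is an isomorphism from $\Hi(j)$ onto $\Q_N(b)$.
\end{prop}

\begin{proof}
Fix $z_2,\dots,z_N$ and put $w=\sum_{p\ge2}A(z_p)$. On the remaining curve, $(L^k)^{\boxtimes N}$ twisted by minus the divisor restricts to
\[
L^{mg+q}\otimes[\al]\otimes\mathcal O\Bigl(-\sum\eta_l\Bigr)\otimes w^{-m}.
\]
By \eqref{eq:c} this is the restriction of $S^*\Theta$. Hence $J$ exists. By the Poincar\'e--Lelong formula, $\log|J|^2+mH+\sum V(z_p)$ is harmonic in each variable, which gives \eqref{eq:norm}.

A transposition multiplies $J$ by a constant. This constant is $(-1)^m$, because $J$ vanishes to order exactly $m$ on the fixed diagonal. So division by $J$ identifies $\Q_N(b)$ with the symmetric holomorphic sections of $S^*\Theta$. These descend to the symmetric power, and then to $\T$.
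\end{proof}

We define $I_N(b)\theta=J\,S^*\theta$, with $J$ of $L^2$ norm one. Then $|J|^2\om^{\otimes N}$ is a probability measure, the \emph{Coulomb gas}. Writing $\E$ for its expectation, we have
\begin{equation}\label{eq:gram}
\langle I_N\theta,I_N\theta'\rangle=\E\bigl[(\theta,\theta')(S)\bigr].
\end{equation}
For $a\in H^1(M,\Z)$, let $W_a$ be an element of the Heisenberg group covering the translation by $a/m$. The uniqueness of $J$ shows that, up to a phase,
\begin{equation}\label{eq:shift}
\text{replacing $c$ by $c+a/m$ replaces $I_N$ by $I_NW_a^{-1}$.}
\end{equation}

\subsection{Variation of the parameter}

Call a family over a polydisc $P$ \emph{holomorphic} if three conditions hold. First, $T^{0,1}_{j_\tau}M$ is spanned locally by $Z_\tau=\partial_{\bar z}-\mu_\tau\partial_z$, with $\mu_\tau$ holomorphic in $\tau$. The product almost complex structure on $P\times M$ is then integrable. Second, $\al_\tau(Z_\tau)$ is holomorphic in $\tau$. Third, the $\eta_l(\tau)$ are holomorphic sections of $P\times M$.

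Any finite set of tangent vectors at $b$ is tangent to such a family: take $\mu_\tau$ and $\al_\tau(Z_\tau)$ affine in $\tau$, and local sections with the prescribed derivatives. This construction respects smooth or analytic dependence on further parameters.

In a holomorphic family, $P\times\T$ with its product almost complex structure is the relative Picard variety. So $A$, $c$ and $S$ are holomorphic. The pull-back of $\Theta$ to $P\times\T$ has curvature of type $(1,1)$, and is therefore holomorphic. By the seesaw theorem, $J$ can be chosen holomorphic on $P\times M^N$, after shrinking $P$ and dropping the normalization. A holomorphic frame $\theta_s(\tau)$ of $\Hi$ then gives holomorphic maps $\tau\mapsto J\,S^*\theta_s$ with values in the fixed space $\mathcal P_N$.

Away from its divisor, $J$ satisfies
\begin{equation}\label{eq:chern}
\nabla J=(\partial\log|J|^2)\,J .
\end{equation}
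By \eqref{eq:norm} and Cauchy's formula, it can thus be chosen smoothly in any smooth family. Along a path $b_t$ define $\Xi_t$ by $\nabla_tJ_t=\Xi_tJ_t$. Here $z$ is fixed, and the derivative on $\Theta$ is covariant along the curve $S_t(z)$. Then
\begin{equation}\label{eq:deriv}
\frac d{dt}(J\,S^*\theta)=\Xi\,J\,S^*\theta+J\,(\dot\theta+\nabla_{\dot S}\theta)(S).
\end{equation}

\begin{lem}\label{lem:var}
\begin{enumerate}
\item Up to an additive constant, $\Xi_t$ depends only on $b_t$ and $\dot b_t$. If $\al$ and $\eta$ are fixed, then
\[
\Xi_t=-m\sum_{p\ne r}G'_t(z_p,z_r)-\sum_pV'_t(z_p)+\text{\rm constant}.
\]
The prime denotes $\partial_\tau$ in a holomorphic disc through $j_t$ whose derivative with respect to $\re\tau$ is $dj_t/dt$.
\item Along any path of complex structures, $\int_M\dot A_t\,\om=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Differentiating \eqref{eq:chern} in $t$ expresses $d\Xi_t$ through the first variations of $j$, $\al$, $S$ and \eqref{eq:norm}. These depend only on $\dot b_t$, and the complement of the divisor is connected. So we may compute in a holomorphic disc. When $\al$ and $\eta$ are fixed, \eqref{eq:chern} holds on $P\times M^N$ and gives $\Xi=\partial_\tau\log|J|^2$.

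For (2), give $\mathcal O(y)$ the metric for which its canonical section has norm $e^{-G(\cdot,y)}$. Then $\mathcal O(y)\otimes L^{-1}$ is flat. Its holonomy along a loop $\gamma$ is $\exp(2\int_\gamma\partial_xG(x,y))$, times a factor independent of $j$ and $y$. For every $j$, the exponent has mean zero in $y$. It remains to differentiate in $t$.
\end{proof}

\section{The Coulomb gas}\label{sec:gas}

For a configuration of distinct points put $\nu=\sum_p\delta_{z_p}-N\om$. A \emph{kernel} is a smooth function $K$ on the complement of the diagonal of $M^2$ such that
\[
\|K\|=\max_{n\le4}\ \sup\ d^{\,n}|\nabla^nK|<\infty .
\]
Set $B(K)=\iint_{x\ne y}K\,d\nu\,d\nu$. If $K$ is symmetric and $K_1(x)=\int K(x,\cdot)\om$, then
\begin{equation}\label{eq:sum}
\sum_{p\ne r}K(z_p,z_r)=B(K)+2N\langle\nu,K_1\rangle+N^2\int K_1\om .
\end{equation}

We call $K$ \emph{regular} if, near the diagonal and in a local coordinate, it is a smooth function of $x$, $|y-x|\ge0$ and $(y-x)/|y-x|$. Its value at $|y-x|=0$ is its \emph{symbol}, a function of $x$ and of the direction of $u\in T_xM$.

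Here is the main example. Let $j_t$ be a smooth family of complex structures and $\psi_t$ a smooth family of diffeomorphisms. The local form of the Green function shows that $G_t(\psi_tx,\psi_ty)-G(x,y)$ is a smooth family of regular kernels, with symbols
\begin{equation}\label{eq:symb}
\rho_t(\psi_tx)-\rho(x)-\log\bigl(|d\psi_t\,u|_{j_t}/|u|_j\bigr).
\end{equation}

The constants of this section are uniform in compact families of parameters.

\begin{lem}\label{lem:energy}
There is $C_0$ such that $\En=H+\frac12N\log N+C_0N$ satisfies $\En\ge N$ and
\begin{align}
|\langle\nu,f\rangle|^2&\le\En\,\bigl(\|df\|_{L^2}^2+N^{-1}\|\Delta f\|_{L^2}^2\bigr),\label{eq:lin}\\
|B(K)|&\le C\,\|K\|\,\En\label{eq:comm}
\end{align}
for all smooth functions $f$ and all kernels $K$.
\end{lem}

\begin{proof}
Let $p_t$ be the heat kernel and $Y=2\pi\int_0^\infty e^{-Nt}p_t\,dt$. The short time asymptotics of $p_t$ show that the positive function $Y$ is bounded below by a constant $\kappa_0>0$ where $d\le N^{-1/2}$. They also show that
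\[
G_N=G-Y+\frac{2\pi}N=2\pi\int_0^\infty(1-e^{-Nt})(p_t-1)\,dt
\]
equals $\frac12\log N+O(1)$ on the diagonal. Let $n(z)$ be the number of pairs $p\ne r$ at distance at most $N^{-1/2}$. Let $\nu_\lambda$ be the coefficients of $\nu$ in an orthonormal eigenbasis of $\Delta$. For large $C_0$ we obtain
\begin{equation}\label{eq:low}
\En\ge N+\kappa_0\,n(z)+\sum_{\lambda>0}\frac{2\pi N}{\lambda(\lambda+N)}|\nu_\lambda|^2 .
\end{equation}
The Cauchy--Schwarz inequality gives \eqref{eq:lin}.

Use a dyadic partition of unity in the distance to write $K=K^0+\sum_\delta K^\delta$, where $\delta$ runs over dyadic numbers with $N^{-1/2}\le\delta\le C$. The piece $K^0$ is bounded by $\|K\|$ and supported where $d\le N^{-1/2}$. Hence $|B(K^0)|\le\|K\|(n(z)+CN)$.

The piece $K^\delta$ vanishes near the diagonal, is supported where $d\le\delta$, and has derivatives of order $n\le4$ bounded by $C\|K\|\delta^{-n}$. By Schur's test, the operator with kernel $(1+\delta^2\Delta_x)(1+\delta^2\Delta_y)K^\delta$ has norm at most $C\|K\|\delta^2$. Thus
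\[
|B(K^\delta)|\le C\|K\|\sum_{\lambda>0}\frac{\delta^2}{(1+\delta^2\lambda)^2}|\nu_\lambda|^2 .
\]
The sum of these fractions over $\delta$ is at most $C\min(\lambda^{-1},N\lambda^{-2})$. Now \eqref{eq:comm} follows from \eqref{eq:low}.
\end{proof}

\begin{lem}\label{lem:moment}
For $0\le s\le1$ one has $\E\,e^{s\En}\le e^{C_1sN}$.
\end{lem}

\begin{proof}
By \cite{GL}, $M$ has a partition into $N$ sets of area $1/N$ and diameter at most $CN^{-1/2}$. Choose one uniformly distributed point in each set, independently. Since $G$ has mean zero, the mean of $H$ is minus the sum of the averages of $G$ over the squares of these sets. It is therefore at most $-\frac12N\log N+CN$. The mean of $\sum V(z_p)$ is zero. Counting the $N!$ labellings and using Jensen's inequality, we get
\[
\int_{M^N}e^{-m\En-\sum V(z_p)}\ge\frac{N!}{N^N}e^{-CN}\ge e^{-C'N}.
\]
As $V$ is bounded below, $\E\,e^{m\En}\le e^{C''N}$. H\"older's inequality concludes.
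\end{proof}

We call a sequence of events \emph{negligible} if its probability decays exponentially in $N$. By lemma \ref{lem:moment}, the complement of
\[
\A_N=\{\En\le(C_1+1)N\}
\]
is negligible.

\section{Proof of theorem \ref{th:unit}}\label{sec:unit}

The function $(\theta,\theta')$ on $\T$ has an absolutely convergent Fourier series, and its constant term is $\langle\theta,\theta'\rangle$. By \eqref{eq:gram}, the theorem reduces to the following statement.

\begin{prop}
Uniformly in the non-trivial characters $\chi$ of $\T$, one has $\E\,\chi(S)=O(\eps_N)$.
\end{prop}

\begin{proof}
Write $d\log(\chi\circ A)=2\pi i\gamma$. The form $\gamma$ is harmonic and non-zero, with integral periods. Define a symplectic vector field $X$ by
\[
\iota_X\om=\|\gamma\|_{L^2}^{-2}*\gamma+dh,
\]
where $h$ is chosen so that $X$ vanishes at the quasi-holes. We take $h$ to depend linearly on the first term, and to be analytic in the analytic case. Put $f=\gamma(X)$, so that $\int f\om=1$. As $\chi$ varies, $X$ and $f$ stay in bounded subsets of finite-dimensional spaces. This makes the estimates below uniform.

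Let $\phi_t$ be the flow of $X$, acting on all the particles. Set
\[
F_t(z)=\log\frac{|J(\phi_tz)|^2}{|J(z)|^2},\qquad
P_t(z)=2\pi\sum_p\int_0^tf(\phi_sz_p)\,ds .
\]
The flow preserves $\om$, so a change of variables gives
\begin{equation}\label{eq:inv}
\E\,e^{F_t}=1,\qquad\E\,\chi(S)=\E\bigl[\chi(S)\,e^{F_t+iP_t}\bigr].
\end{equation}
The kernel $K_t=G(\phi_t\cdot,\phi_t\cdot)-G$ has mean zero in each variable, and the quasi-holes are fixed. By \eqref{eq:norm} and \eqref{eq:sum},
\begin{equation}\label{eq:F}
F_t=-mB(K_t)-2\sum_{p,l}K_t(z_p,\eta_l)-\sum_p(v\circ\phi_t-v)(z_p).
\end{equation}
Lemma \ref{lem:energy} gives $|\partial_t^nF_t|\le C_n\En$ for $|t|\le1$. In particular $|F_t|\le C|t|\En$. By lemma \ref{lem:moment} and the Cauchy--Schwarz inequality, for every negligible sequence $E_N$ there is $t_0>0$ such that
\begin{equation}\label{eq:bad}
\sup_{|t|\le t_0}\E\bigl[1_{E_N}e^{F_t}\bigr]\quad\text{decays exponentially in $N$.}
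\end{equation}

\emph{Smooth data.} Take for $E_N$ the complement of $\A_N$. Integrate the second identity of \eqref{eq:inv} against $\psi\in C_c^\infty(-t_0,t_0)$ of integral one. By \eqref{eq:bad}, only $\A_N$ matters. There \eqref{eq:lin} gives $\dot P_t=2\pi N+O(\sqrt N)$. So the first derivative of $F_t+iP_t$ has modulus at least $N$, and all its derivatives are $O(N)$. Integrating by parts $n$ times,
\[
\Bigl|\int\psi(t)e^{F_t+iP_t}dt\Bigr|\le C_nN^{-n}\int_{-t_0}^{t_0}e^{F_t}dt .
\]
The first identity of \eqref{eq:inv} now gives $\E\,\chi(S)=O(N^{-n})$.

\emph{Analytic data.} By elliptic regularity, $v$ is analytic, $G$ is analytic off the diagonal, and $G+\log|x-y|$ is analytic near it. In a coordinate, $|\phi_tx-\phi_ty|^2$ is a quadratic form in $x-y$. Its coefficients are analytic in $(t,x,y)$, and it is the Euclidean form at $t=0$. Consequently $K_t$ extends to a bounded holomorphic family of kernels for $t$ in a complex disc independent of $N$.

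By \eqref{eq:F} and \eqref{eq:comm}, $F_t$ extends to this disc with $|F_t|\le C\En$. Likewise $|P_t|\le CN$. For fixed $N$ both functions are bounded in $z$, so \eqref{eq:inv} persists for complex $t$.

Take $t=i\sigma$ with $\sigma>0$. Since $F_0=0$ and $\dot F_0$ is real, Cauchy's estimate gives $\re F_{i\sigma}\le C\sigma^2\En$. Similarly, using \eqref{eq:lin},
\[
\re(iP_{i\sigma})\le-2\pi\sigma N+C\sigma\sqrt{\En}+C\sigma^2N\le-2\pi\sigma N+1+C'\sigma^2\En .
\]
Lemma \ref{lem:moment} yields $|\E\,\chi(S)|\le\exp(1-2\pi\sigma N+C''\sigma^2N)$. We conclude by fixing a small $\sigma$.
\end{proof}

\section{Curvature and parallel transport}\label{sec:geo}

\begin{proof}[Proof of theorem \ref{th:flat}]
The projected connection of $\Hi\subset L^2(\T,\Theta)$ commutes with the Heisenberg group. By Schur's lemma its curvature $R^{\Hi}$ is scalar, and its parallel transport is $U(j_0,j_1)$ up to a phase.

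Consider first a holomorphic family, with a holomorphic choice of $J$, and put $Z_N=\|J\|_{L^2}^2$. Let $\Gamma$ be the Gram matrix of a holomorphic frame $\theta_s$ of $\Hi$, and $\Gamma_N$ that of the frame $J\,S^*\theta_s$. Theorem \ref{th:unit} says that
\begin{equation}\label{eq:Gamma}
\Gamma_N/Z_N-\Gamma=O(\eps_N).
\end{equation}

We claim that \eqref{eq:Gamma} holds in $C^2$. Change variables in \eqref{eq:gram} by diffeomorphisms of $M$, smooth in $\tau$, which send $\eta(0)$ to $\eta(\tau)$. Regular kernels are bounded. So all derivatives in $\tau$ of $mH+\sum V(z_p)$, of the logarithm of the Jacobian and of $S$ are then $O(N^2)$. Hence the $C^4$ norm of $\Gamma_N/Z_N$ is $O(N^8)$. The claim follows from the inequality $\|u\|_{C^2}^2\le C\|u\|_{C^0}\|u\|_{C^4}$.

In these frames the connection matrices are $\Gamma_N^{-1}\partial\Gamma_N$ and $\Gamma^{-1}\partial\Gamma$. Therefore
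\begin{align}
\Gamma_N^{-1}\partial\Gamma_N&=\Gamma^{-1}\partial\Gamma+\partial\log Z_N+O(\eps_N),\label{eq:conn}\\
R^{\Q_N}&=R^{\Hi}-\partial\bar\partial\log Z_N+O(\eps_N).\label{eq:curv}
\end{align}
By \eqref{eq:deriv} and lemma \ref{lem:var}, the difference of the two connections modulo scalars depends only on the tangent vector to the parameter. So does $d\Pi_N$, and $R^{\Q_N}=\Pi_N\,d\Pi_N\wedge d\Pi_N$. Since all tangent vectors are tangent to holomorphic families, \eqref{eq:curv} proves (1) in general. Integrating \eqref{eq:conn} along a path proves (2) up to a scalar. This scalar has modulus $1+O(\eps_N)$, because parallel transport is unitary.

On a slice $P\times\{z\}$ avoiding the divisor, the bundle $(L^k)^{\boxtimes N}$ is constant. Hence
\begin{equation}\label{eq:slice}
\frac i{2\pi}\partial\bar\partial\log|J|^2=m\,S^*\Omega\quad\text{on }P\times\{z\}.
\end{equation}
The family in (3) is holomorphic, and $\Hi$, $H$, $V$ are constant along it. So $\log Z_N$ and $\log|J(z)|^2$ differ by a constant. By \eqref{eq:c}, $S$ moves by $-[\beta]/m$ when $\al$ moves by $\beta$. The right side of \eqref{eq:slice} is thus $\Omega/m$, and \eqref{eq:curv} gives (3).
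\end{proof}

\begin{proof}[Proof of corollary \ref{cor:hol}]
The space of complex structures is contractible, so $c$ can be chosen continuously on it. Independence of the path follows from theorem \ref{th:flat}.

Given $\Phi$, the definition of $A$ shows that $S_j\circ\phi=\kappa\circ S_{\phi^*j}$, where $\kappa$ is an affine map of $\T$ with linear part $(\phi^*)^{-1}$. The bundles $\kappa^*\Theta$ and $\Theta$ have the same curvature. By proposition \ref{prop:fact} their pull-backs by $S_{\phi^*j}$ are isomorphic, so they are isomorphic. Thus $\kappa$ lifts to $\Theta$ with its connection. By the uniqueness of $J$, the maps $I_N$ intertwine $\Phi^*$ with the pull-back by this lift, up to a phase. This pull-back normalizes the Heisenberg group as stated, and $U(\phi^*j,j)$ commutes with the group.

When a quasi-hole goes around $\gamma$, equation \eqref{eq:c} shifts $c$ by $a/m$, where $\pm a$ is Poincar\'e dual to $\gamma$. By \eqref{eq:shift}, $I_N^{-1}T_\gamma I_N$ equals $W_a^{-1}+O(\eps_N)$ up to a phase. Finally, the commutator of $W_a$ and $W_{a'}$ is $e^{\pm2\pi i\Omega(a,a')/m}$.
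\end{proof}

\section{Preliminaries for the proofs of theorems \ref{th:top} and \ref{th:visc}}\label{sec:stress}

In this section the parameter is fixed. The term containing $\mu$ in the next statement measures the shear stress of the gas.

\begin{prop}\label{prop:stress}
Let $K$ be a regular kernel whose symbol in holomorphic coordinates is $\sigma_0(x)+\mu(x)\bar u/u$, with $\mu$ vanishing near the quasi-holes. For every $\epsilon>0$, the events
\[
\Bigl|\frac1NB(K)+\int_M\sigma_0\,\om\Bigr|>\epsilon
\]
are negligible.
\end{prop}

By lemmas \ref{lem:energy} and \ref{lem:moment}, it follows that $B(K)/N$ tends to $-\int\sigma_0\om$ in mean square. We begin with two simpler estimates.

\begin{lem}\label{lem:negl}
Let $f$ be a smooth function, and $T$ an area-preserving diffeomorphism equal to the identity near the quasi-holes. For every $\epsilon>0$, the events
\[
|\langle\nu,f\rangle|>\epsilon\sqrt N\qquad\text{and}\qquad B\bigl(G(T\cdot,T\cdot)-G\bigr)<-\epsilon N
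\]
are negligible.
\end{lem}

\begin{proof}
It suffices to work on $\A_N$. A change of variables gives
\[
\E\exp\bigl(-mB(G(T\cdot,T\cdot)-G)-\langle\nu,V\circ T-V\rangle\bigr)=1 .
\]
The last term in the exponent is $O(\sqrt N)$ on $\A_N$. Markov's inequality then handles the second event.

Smooth functions which are locally constant near the quasi-holes are dense in the Sobolev space $H^1$. By \eqref{eq:lin} we may assume that $f$ is such a function, real and of mean zero. Let $\psi_t$ be its gradient flow and $K_t=G(\psi_t\cdot,\psi_t\cdot)-G$. Then $\|K_t\|=O(t)$. Since $(\psi_t)_*\om=(1+t\Delta f+O(t^2))\om$, the mean of $K_t$ in one variable is $2\pi tf+O(t^2)$ in $C^2$.

Take $t=-s/\sqrt N$ with $|s|\le1$. On $\A_N$, equation \eqref{eq:sum} and lemma \ref{lem:energy} give
\[
H(\psi_tz)-H(z)\le-4\pi s\sqrt N\langle\nu,f\rangle+Cs^2N+C\sqrt N .
\]
The logarithm of the Jacobian and the variation of $\sum V(z_p)$ are $O(\sqrt N)$. A change of variables therefore yields
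\[
\E\bigl[1_{\A_N}\exp(4\pi ms\sqrt N\langle\nu,f\rangle)\bigr]\le\exp(C's^2N+C'\sqrt N).
\]
Apply Markov's inequality with small $s$ of either sign.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:stress}]
\emph{A limit functional.} Suppose that the events of the proposition are not negligible. For arbitrarily large $N$, they then contain a configuration of $\A_N$ which avoids any given finite list of the events of lemma \ref{lem:negl}. Take the net of configurations indexed by these lists and by lower bounds on $N$. By \eqref{eq:comm} and Tychonoff's theorem, it has a subnet along which
\[
\Lambda(K')=\lim B(K')/N
\]
exists for every kernel $K'$. The functional $\Lambda$ is linear, real on real kernels, and bounded by $C\|K'\|$. We shall show that $\Lambda(K)=-\int\sigma_0\om$, which is a contradiction.

We have $B(f\otimes f')=\langle\nu,f\rangle\langle\nu,f'\rangle-\sum_p(ff')(z_p)$. Hence $\Lambda(f\otimes f')=-\int ff'\om$. By density, $\Lambda(K')=-\int K'(x,x)\om$ whenever $K'$ is smooth on $M^2$.

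If a regular kernel has zero symbol, cutting it off to distances at most $\delta$ produces a kernel of norm $O(\delta)$. The remainder is smooth and zero on the diagonal. So $\Lambda$ vanishes on such a kernel. We may therefore regard $\Lambda$ as a continuous functional on smooth symbols. On functions of $x$ alone it is $f\mapsto-\int f\om$.

Fix a holomorphic chart avoiding the quasi-holes, with coordinate $w$. By a partition of unity, it is enough to show that
\[
\Sigma(f)=\Lambda(f\,\bar u/u)
\]
vanishes for $f$ supported in this chart. Let $T$ be area-preserving and supported in the chart. The second event of lemma \ref{lem:negl} and formula \eqref{eq:symb} give
\begin{equation}\label{eq:quasi}
\Lambda\bigl(\log(|dT\,u|/|u|)\bigr)\le0 .
\end{equation}
We may use Euclidean norms here. Indeed $\rho$ and the conformal factor contribute functions of the form $f\circ T-f$, which have mean zero.

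\emph{Oscillating shears.} Let $\varpi$ be the density of $\om$ in the chart. Fix a real smooth function $\chi$ supported there, an angle $\varphi$, and a smooth $1$-periodic function $h$. Put $\ell(w)=\operatorname{Im}(e^{-i\varphi}w)$. Let $T_{\delta,s}$ be the time-one map of the Hamiltonian $\delta^2\varpi\chi\,h(\ell/\delta+s)$. With $\vartheta=\ell(w)/\delta+s$, the equations of motion are
\[
\dot w=\delta\chi(w)h'(\vartheta)e^{i\varphi}+\delta^2h(\vartheta)Y(w),\qquad
\dot\vartheta=\delta\,h(\vartheta)\,\ell(Y(w)),
\]
for a fixed smooth vector field $Y$. Thus $T_{\delta,s}(w)=w+\delta\,\mathcal T(w,\vartheta,\delta)$, where $\mathcal T$ is smooth, periodic in $\vartheta$, and equal to $\chi(w)h'(\vartheta)e^{i\varphi}$ at $\delta=0$. It follows that $dT_{\delta,s}\,u$ is a smooth function of $(w,\vartheta,\delta,u)$. Its value at $\delta=0$ is $u+\chi h''(\vartheta)\ell(u)e^{i\varphi}$.

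Average \eqref{eq:quasi} over $s\in[0,1]$. This removes the fast variable $\vartheta$, and the averaged symbols converge in $C^\infty$ as $\delta\to0$. We obtain $\int_0^1e_\varphi(h''(s))\,ds\le0$, where
\[
e_\varphi(t)=\Lambda\Bigl(\log\frac{|u+t\chi\,\ell(u)e^{i\varphi}|}{|u|}\Bigr).
\]
The function $e_\varphi$ is smooth and vanishes at $0$. Now $h''$ is an arbitrary smooth function of mean zero. Approximating a step function, we get
\[
\lambda\,e_\varphi(t)+(1-\lambda)\,e_\varphi\bigl(-\lambda t/(1-\lambda)\bigr)\le0,\qquad0<\lambda<1 .
\]
Dividing by $\lambda$ and letting $\lambda\to0$ gives
\begin{equation}\label{eq:tangent}
e_\varphi(t)\le t\,e_\varphi'(0)\qquad\text{for all }t\in\R .
\end{equation}

\emph{Conclusion.} Put $\kappa(t)=it/(2-it)$, so that $|\kappa|<1$. Then
\[
\log\frac{|u+t\,\ell(u)e^{i\varphi}|}{|u|}=\frac12\log\Bigl(1+\frac{t^2}4\Bigr)+\log\Bigl|1+\kappa(t)e^{2i\varphi}\frac{\bar u}u\Bigr| .
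\]
Average \eqref{eq:tangent} over $\varphi$ with the non-negative weight $1+\re(\zeta e^{-2i\varphi})$, where $|\zeta|=1$. The last logarithm averages to $\frac12\re(\zeta\kappa(t)\bar u/u)$. As $\zeta$ is arbitrary,
\begin{equation}\label{eq:key}
\Bigl|\Sigma\Bigl(\kappa(t\chi)-\frac{it\chi}2\Bigr)\Bigr|\le\int_M\log\Bigl(1+\frac{t^2\chi^2}4\Bigr)\om .
\end{equation}

Letting $t\to0$ gives $|\Sigma(\chi^2)|\le\int\chi^2\om$. Let $f\ne0$ be real, and let $0\le\chi_0\le1$ be a cutoff equal to $1$ on its support. Then $f$ is the difference of the squares of $\chi_0(f+2\|f\|_\infty)^{1/2}$ and $\chi_0(2\|f\|_\infty)^{1/2}$. Hence $|\Sigma(f)|\le C\|f\|_\infty$, for complex $f$ as well.

In particular $\Sigma(\kappa(t\chi))$ is bounded in $t$. So \eqref{eq:key} gives $t|\Sigma(\chi)|=O(\log t)$ as $t\to\infty$, and $\Sigma(\chi)=0$.
\end{proof}

\section{Action of the prequantum bundle automorphisms and proof of theorem \ref{th:top}}\label{sec:top}

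We realize the Heisenberg group by automorphisms of $L^k$ which are the identity over $D$. We may assume $\|O_N\|=1$. It is enough to show that, for each $a$ in a basis of $H^1(M,\Z)$,
\begin{equation}\label{eq:goal}
[I_N^*O_NI_N,W_a]=O(N^{-\infty}).
\end{equation}
Indeed, averaging over the Heisenberg group then shows that $I_N^*O_NI_N$ is scalar modulo $O(N^{-\infty})$, and theorem \ref{th:unit} concludes.

\subsection{A periodic family}

Represent $a$ by a closed form $\beta$ vanishing near $D$ and near the quasi-holes. Define $X$ by $\iota_X\om=\beta$, and let $\phi_t$ be its flow. Consider the path $b_t=(\phi_t^*j,\al,\eta)$. The complex structure of $\T$ is constant along it, and $G$, $V$, $\rho$ are pulled back by $\phi_t$. So the normalized sections satisfy $|J_t|=|J_0|\circ\phi_t$. Write $I_t=I_N(b_t)$ and
\[
\mathcal M(t)=I_t^*O_NI_t\in\operatorname{End}\Hi(j).
\]

\begin{lem}\label{lem:per}
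One has $\mathcal M(t+1/k)=W_a\mathcal M(t)W_a^{-1}$. In particular $\mathcal M$ has period $m/k$.
\end{lem}

\begin{proof}
Since $\al$ is closed, the curvature of $L^k$ is $-2\pi ik\om$. Pull-back by $\phi_t$, lifted by parallel transport, therefore sends the parameter $(j,\al,\eta)$ to $(\phi_t^*j,\al+kt\beta,\eta)$. The map $S$ of the latter is $S_0\circ\phi_t$. By \eqref{eq:c}, the map of $b_t$ is
\[
S_t=S_0\circ\phi_t+\frac{kt}m\,a .
\]
At $t=1/k$ the additional potential $\beta$ has integral periods. It is removed by a gauge transformation equal to $1$ on $D$. We obtain an automorphism $\Phi$ of $L^k$ which preserves the connection, covers $\phi_{1/k}$ and is the identity over $D$.

We have $S_t\circ\phi_{1/k}=S_{t+1/k}-a/m$. By the uniqueness of $J$ and \eqref{eq:shift}, $\Phi^*I_t=I_{t+1/k}W_a$ up to a phase. The lemma follows, because $O_N$ commutes with $\Phi^*$ and $W_a^m$ is scalar.
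\end{proof}

\subsection{The frequencies of the family}

The non-zero frequencies allowed by lemma \ref{lem:per} have modulus at least $2\pi k/m\ge2\pi N$. We now show that the states oscillate more slowly than this.

\begin{lem}\label{lem:slow}
There are $t_0>0$ and a choice of the phase of $J_t$ with the following property. Let $\psi\in C_c^\infty(-t_0,t_0)$ and $\theta\in\Hi(j)$, and put $\Psi(t)=\psi(t)I_t\theta$. Then the Fourier transform of $\Psi$ satisfies
\[
\int_{|s|\ge N}\|\widehat\Psi(s)\|^2ds=O(N^{-\infty}).
\]
\end{lem}

\begin{proof}
We use lemma \ref{lem:var}. The kernel $G'_t$ is regular and has mean zero in each variable. The function $V'_t$ has mean zero. It is smooth, because $j$ does not vary near the quasi-holes. The constant in \eqref{eq:norm} does not depend on $t$, so the additive constant in $\Xi_t$ is imaginary. We can prescribe it by choosing the phase of $J_t$.

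Since $\rho_t=\rho\circ\phi_t$, the number $\int\rho'_0\om$ is imaginary. So we may arrange that
\begin{equation}\label{eq:Xi}
\Xi_t=-mB(G'_t)-\langle\nu,V'_t\rangle-mN\int\rho'_0\,\om .
\end{equation}
By \eqref{eq:symb}, the symbol of $G_0'$ is $\rho'_0-\frac12\dot\mu\,\bar u/u$, where $\dot\mu$ is the variation of the Beltrami coefficient. Proposition \ref{prop:stress} and \eqref{eq:lin} show that
\[
\A'_N=\A_N\cap\{|\Xi_0|\le N/4\}
\]
has negligible complement.

On $\A_N$, lemma \ref{lem:energy} gives $|\partial_t^n\Xi_t|\le C_nN$. Together with lemma \ref{lem:var}(2), it also gives $|\partial_t^nS_t|\le C_n\sqrt N$ for $n\ge1$. Choose $t_0$ so small that $|\Xi_t|\le N/2$ on $\A'_N$ for $|t|\le t_0$. We also require \eqref{eq:bad} for the complement of $\A'_N$; its proof applies to the present flow. As $|J_t|^2=e^{F_t}|J_0|^2$, Plancherel's formula shows that this complement contributes an exponentially small amount.

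Let $z\in\A'_N$. Trivialize $\Theta$ by parallel transport along $t\mapsto S_t(z)$. Then
\[
\widehat\Psi(s)(z)=J_0(z)\int\psi(t)\,\theta(S_t(z))\exp\Bigl(-ist+\int_0^t\Xi_{t'}(z)\,dt'\Bigr)dt .
\]
For $|s|\ge N$, the first derivative of the exponent has modulus at least $|s|/2$, and its higher derivatives are $O(N)$. The $n$-th derivative of the amplitude is $O(N^{n/2})$. Integrating by parts $n$ times,
\[
|\widehat\Psi(s)(z)|\le C_n|s|^{-n/2}\int_{-t_0}^{t_0}|J_t(z)|\,dt .
\]
Each $J_t$ has norm one, so the lemma follows.
\end{proof}

We can now prove \eqref{eq:goal}. Let $h(t)=\langle O_NI_t\theta,I_t\theta'\rangle$ be a matrix coefficient of $\mathcal M$. It is uniformly bounded, and by lemma \ref{lem:per} it has a Fourier series $\sum_lh_le^{i\lambda_lt}$ with $\lambda_l=2\pi kl/m$.

Take $\psi$ real with $\int\psi^2=1$, and apply lemma \ref{lem:slow} to $\theta$ and $\theta'$. Up to an error which is $O(N^{-\infty})$ in $L^1$, the function $\psi^2h$ has its spectrum in $[-2N,2N]$. Hence, uniformly in $l\ne0$,
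\[
\int\psi^2h\,e^{-i\lambda_lt}dt=O(N^{-\infty}).
\]
The Fourier transform of $\psi^2$ decays rapidly, so this integral equals $h_l+O(N^{-\infty})$. Thus $h_l=O(N^{-\infty})$ uniformly in $l\neq0$.

By \eqref{eq:deriv} and \eqref{eq:Xi}, $h''$ is bounded by a power of $N$. So also $|h_l|\le N^Cl^{-2}$. The two bounds give $\sum_{l\ne0}|h_l|=O(N^{-\infty})$. Therefore $\mathcal M(1/k)=\mathcal M(0)+O(N^{-\infty})$. By lemma \ref{lem:per}, this is \eqref{eq:goal}. \qed

\section{Proof of theorem \ref{th:visc}}\label{sec:visc}

\subsection{The scalar curvature}

Choose $J$ holomorphic in $\tau$, and let $b_N(\tau)$ be the constant in \eqref{eq:norm}. Write $\square=\partial_\tau\partial_{\bar\tau}$. By \eqref{eq:curv}, we have to find the limit of $N^{-1}\square\log Z_N$.

First, proposition \ref{prop:stress} and \eqref{eq:lin} give
\begin{equation}\label{eq:v1}
\frac1N\partial_\tau(\log Z_N-b_N)=\frac1N\E\bigl[-mB(\partial_\tau G)-\langle\nu,\partial_\tau V\rangle\bigr]\longrightarrow m\,\partial_\tau\int_M\rho\,\om .
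\end{equation}
The left side is locally bounded, by lemmas \ref{lem:energy} and \ref{lem:moment}. So the convergence holds in the sense of distributions.

Next we compute $\square b_N$. Let a dot denote the derivative in $\re\tau$. Since $S$ is holomorphic, \eqref{eq:slice} reads
\[
\square b_N-m\sum_{p\ne r}\square G(z_p,z_r)-\sum_p\square V(z_p)=Q\Bigl(\dot c+\sum_p\dot A(z_p)\Bigr).
\]
Here $Q$ is a quadratic form on $H^1(M,\R)$ which depends on $\tau$ but not on $N$. The functions $G$, $V$ and $\dot A$ have mean zero in each variable. We integrate this identity over $M^N$. We also project it onto the functions of $(z_1,z_2)$ with mean zero in both variables. The results are
\[
\square b_N=N\int_MQ(\dot A)\,\om+Q(\dot c),\qquad-m\,\square G(x,y)=Q\bigl(\dot A(x),\dot A(y)\bigr).
\]
Let $y$ tend to $x$ in the second identity. By \eqref{eq:symb},
\[
Q(\dot A)=-m\,\square\rho+m\,\square\log|u|_{j_\tau}.
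\]
Up to a factor independent of $\tau$, we have $|u|^2_{j_\tau}=|u+\mu_\tau\bar u|^2/(1-|\mu_\tau|^2)$. Therefore
\[
\frac1N\square b_N\longrightarrow-m\,\square\int_M\rho\,\om+\frac m2\int_M\frac{|\partial_\tau\mu_\tau|^2}{(1-|\mu_\tau|^2)^2}\,\om .
\]
Add the $\bar\tau$ derivative of \eqref{eq:v1}. The terms containing $\rho$ cancel, and (1) is proved.

\subsection{The charge}

We may assume that $f$ has mean zero. Let $X'$ be the $(1,0)$ part of $X$, and put $K=(X'_x+X'_y)G$. This kernel is regular, with a symbol of the form $\sigma_0+\mu\,\bar u/u$, and $\mu$ vanishes near the quasi-holes. An integration by parts gives
\[
\int_MX'G(\cdot,y)\,\om=-\pi if(y).
\]
By \eqref{eq:chern}, \eqref{eq:norm} and \eqref{eq:sum},
\begin{align*}
\Op_N(f)(J\,S^*\theta)={}&\Bigl(\Bigl(1-\frac{mN}k\Bigr)\langle\nu,f\rangle+\frac{mB(K)+\sum_p(X'V)(z_p)}{2\pi ik}\Bigr)J\,S^*\theta\\
&-\frac1{2\pi ik}\,J\,(\nabla_\xi\theta)(S),
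\end{align*}
where $\xi=\sum_pdA(X)(z_p)$.

The function $dA(X)$ has mean zero, because $X$ is Hamiltonian. By \eqref{eq:lin} and lemma \ref{lem:moment}, the terms containing $\langle\nu,f\rangle$ and $\xi$ tend to zero in $L^2$. The function $X'V$ is smooth, and its integral is $\int(X'v)\om-2\pi i\sum_lf(\eta_l)$. By proposition \ref{prop:stress}, the remaining factor thus converges in mean square to
\[
\frac1{2\pi i}\int_M\Bigl(\frac{X'v}m-\sigma_0\Bigr)\om-\frac1m\sum_lf(\eta_l).
\]
The first term does not involve $\eta$, and we call it $\lambda_0(f)$. By theorem \ref{th:unit}, unit vectors of $\Q_N(b)$ correspond to uniformly bounded sections $\theta$. This proves (2). \qed

\end{document}
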